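# The Length of the Ladder of Comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Skolem's conjecture of 1956: the functions generated from $1$ and $x$ by addition, multiplication and exponentiation, ordered by growth at infinity, have order type $\varepsilon_0$. We also find the exact position of every exponential tower. The functions below a tower of $n$ twos topped by $x$ have as order type a tower of $n+1$ omegas. This was known for $n\le2$.

The proof is formal, and takes place among the transseries, which extend the iterated logarithmic algebra. It shows that the order type is still $\varepsilon_0$ when $x$ is replaced by finitely many positive infinite series and the factorial is admitted as an operation.

---

**La longueur de l'échelle de comparaison.** Nous démontrons la conjecture de Skolem : les fonctions engendrées par $1$ et $x$ au moyen de la somme, du produit et de l'exponentiation ont pour type d'ordre $\varepsilon_0$. Nous déterminons le rang exact de chaque tour d'exponentielles, et nous étendons le premier résultat aux échelles engendrées par un nombre fini de transséries positives infinies.

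**Contents.** 1. Introduction. 2. Ladders. 3. Steps. 4. Order Types. 5. Examples.

## 1. Introduction

Since du Bois-Reymond and Hardy [H], the growth of a function has been measured against a ladder of comparison. Loeb's iterated logarithmic algebra [Lo] treats the expansions along the ladder $x^a(\log x)^b\cdots$ as formal objects, and transseries do the same once exponentials are allowed. We use this formal calculus to answer an older question: how long is the ladder produced by arithmetic alone?

Let $\mathrm{Sk}$ be the smallest set of functions which contains $1$ and $x$, and which contains $f+g$, $fg$ and $f^g$ whenever it contains $f$ and $g$. Order it by eventual dominance. Put
$$\omega_1=\omega,\qquad \omega_{n+1}=\omega^{\omega_n},\qquad \varepsilon_0=\sup_n\omega_n,\qquad e_0=x,\qquad e_{n+1}=2^{e_n}.$$
Skolem [S] found a subset of $\mathrm{Sk}$ of order type $\varepsilon_0$, and conjectured that all of $\mathrm{Sk}$ has this order type.

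Ehrenfeucht [E] deduced from Kruskal's tree theorem that $\mathrm{Sk}$ is well-ordered. Levitz [Le] bounded its order type by the first ordinal $\alpha$ with $\varepsilon_\alpha=\alpha$. Van den Dries and Levitz [DL] showed that the part below $2^{2^x}$ has type $\omega_3$. The strongest earlier result known to us is due to Berarducci and Mamino [BM]. They proved that the limiting ratios within an archimedean class of $\mathrm{Sk}$ form a discrete set, and deduced the bound $\varepsilon_0$ for the part below $2^{x^x}$.

Writing $\operatorname{ot}$ for order type, we prove (Theorems 4.3.2 and 4.4.4D) that
$$\operatorname{ot}(\mathrm{Sk})=\varepsilon_0,\qquad\qquad \operatorname{ot}\{f\in\mathrm{Sk}: f<e_n\}=\omega_{n+1}\quad(n\ge0).$$

The method is to study differences. Every increasing sequence of Skolem functions turns out to be cofinal in a coset of a convex subgroup, which we call its *step*. If the steps occurring in a set have order type $d$, then the set has order type less than $\omega^{d+1}$. We show that the steps in a range of width $e^w$ can be counted in terms of those in ranges of width $w$. After finitely many logarithms there is nothing left to count.

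The use of asymptotic expansions and of sums of well-ordered sets in this problem comes from [DL] and [BM]. The existence of steps extends the discreteness theorem of [BM].

### 1.1 Discrete and Continuous

Two theories are developed together. The *discrete* theory concerns $\mathrm{Sk}$ itself. The *continuous* theory contains it, and allows as generators arbitrary positive infinite series, with real exponents and iterated logarithms. The letter **D** in a number marks material which is only about $\mathrm{Sk}$.

## 2. Ladders

### 2.1 Transseries

Let $\mathbb T$ be the ordered field of logarithmic-exponential transseries. Put $\ell_0=x$ and $\ell_{d+1}=\log\ell_d$.

We write $a\preceq b$ if $|a|\le n|b|$ for some integer $n$. We write $a\asymp b$ if $a\preceq b\preceq a$, and $a\prec b$ if $b\preceq a$ fails. Finally, $a\sim b$ means $a-b\prec b$. The class of $a$ under $\asymp$ is its *magnitude*, and $a$ is *infinite* if $a\succ1$.

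We use the following standard facts ([DMM]; [ADH, Appendix A]).

**(T1)** $\mathbb T$ is an elementary extension of the real exponential field. The germs at $+\infty$ built from $x$ and real constants by field operations, $\exp$ and $\log$ embed in $\mathbb T$, with their order and these operations. In particular $\mathrm{Sk}\subseteq\mathbb T$.

**(T2)** A transseries is a formal real linear combination of monomials, with reverse well-ordered support. It is the sum of its infinite part, its constant term and its infinitesimal part, all of which lie in $\mathbb T$. The monomials are the elements $e^L$ such that all monomials of $L$ are infinite. Real formal power series can be evaluated at infinitesimals $\epsilon$, and $e^\epsilon$ and $\log(1+\epsilon)$ are given by their Taylor series.

**(T3)** $\mathbb T$ is an increasing union of subfields $\mathbb T_d\supseteq\mathbb R$, each closed under $\exp$ and under evaluation of real power series at infinitesimals. Every positive infinite element of $\mathbb T_d$ exceeds some positive real power of $\ell_d$. Every transseries is less than some iterated exponential of $x$.

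A *convex subgroup* is always an additive subgroup of $\mathbb T$ unless we say otherwise. Examples are
$$O(a)=\{b:b\preceq a\},\qquad o(a)=\{b:b\prec a\}\qquad(a\neq0).$$
Convex subgroups are linearly ordered by inclusion, and each either contains $O(a)$ or lies in $o(a)$. If $H$ is a convex subgroup, so is $tH$, and it depends only on $H$ and the magnitude of $t$. We write $\langle X\rangle$ for the convex subgroup generated by $X$, and $X/H$ for the image of $X$ in the ordered group $\mathbb T/H$.

For positive infinite $f$, define the factorial by Stirling's series:
$$\log f!=\left(f+\tfrac12\right)\log f-f+\tfrac12\log2\pi+\sum_{j\ge1}\frac{B_{2j}}{2j(2j-1)}f^{1-2j}.$$
If $f<g$ are positive infinite, then
$$\log g!-\log f!\ \sim\ (g-f)\log\xi\qquad\text{for some }\xi\in[f,g].\tag{1}$$
Indeed, by (T1) the mean value theorem applies to the first three terms. The sum is a power series in $1/f$, so it changes by $O(1/f-1/g)$.

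### 2.2 Well-Ordered Sets

We recall three facts. The first two are Neumann's lemma [N], and hold in any ordered abelian group. The third follows from Carruth's bound on a finite union by a natural sum [C].

**(W1)** If $A$ and $A'$ are well-ordered, so is $A+A'$, and each of its elements has only finitely many representations $a+a'$.

**(W2)** If $A$ is a well-ordered set of positive elements, then the set of finite sums of elements of $A$ is well-ordered, and each such sum has only finitely many representations.

**(W3)** In a linearly ordered set, a finite union of well-ordered subsets of type at most $\alpha$, where $\alpha\geq1$, is well-ordered of type less than $\alpha\cdot\omega$.

All sums, products and powers of ordinals below are the ordinary ones.

### 2.3 The Ladder and Its Logarithms

**Definition 2.3.1** *(Ladder)* Fix positive infinite transseries $s_1,\dots,s_r$, with $r\ge1$. The *ladder* $\mathcal S$ is the smallest set containing $1,s_1,\dots,s_r$ and closed under $f+g$, $fg$ and $f^g=e^{g\log f}$.

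> **Discrete.** We take $r=1$ and $s_1=x$, so that $\mathcal S=\mathrm{Sk}$.
>
> **Continuous.** The $s_i$ are arbitrary, and we may also require closure under $f\mapsto f!$.

When the factorial is not admitted, all clauses about it are to be omitted.

An *atom* is an element of one of the following forms: $1$; a generator $s_i$; a product of two infinite elements of $\mathcal S$; a power $u^g$ with $u,g\in\mathcal S$, $u\ge2$ and $g$ infinite; or $u!$ with $u\in\mathcal S$ infinite. Induction on expressions shows that the finite elements of $\mathcal S$ are the positive integers, and that every element of $\mathcal S$ is a finite sum of atoms.

**Proposition 2.3.2** *$\mathcal S$ is well-ordered.*

*Proof:* This is Ehrenfeucht's argument. Every element has an expression in which all bases of powers are at least $2$ and all arguments of factorials are infinite. On such arguments each operation is weakly increasing, and its value is at least each argument. Hence a homeomorphic embedding of one expression tree in another gives an inequality between their values. By Kruskal's theorem [K], in any infinite sequence of expression trees some tree embeds in a later one. $\blacksquare$

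Differentiating $f^g$ with respect to $f$ produces $f^{g-1}$. We therefore enlarge the set of logarithms slightly.

**Definition 2.3.3** *(Logarithmic Monoid)* Let $\mathcal H$ consist of all $g$ and $g-1$ with $g\in\mathcal S$ infinite. Let $\mathcal B$ consist of the elements
$$\log s_i,\qquad\log\log s_i,\qquad h\log f\ \ (h\in\mathcal H,\ f\in\mathcal S,\ f\ge2),\qquad\log f!\ \ (f\in\mathcal S\text{ infinite}).$$
Let $\mathcal M$ be the set of finite sums of elements of $\mathcal B$, including $0$. Put
$$\mathcal P=\exp\mathcal M,\qquad\mathcal D=\{\langle X\rangle:X\subseteq\mathcal P\},$$
$$\mathcal G=\{g,\ g\log s_i,\ g\log\log s_i\ :\ g\in\mathcal S,\ 1\le i\le r\}.$$

By §2.2, the countable sets $\mathcal H,\mathcal B,\mathcal M,\mathcal P,\mathcal G$ are well-ordered. The set $\mathcal P$ is closed under multiplication, and its least element is $1$.

**Proposition 2.3.4**

1. *For $f\in\mathcal S$ we have $\log f\in\mathcal M+O(1)$. Thus $f$ has the magnitude of an element of $\mathcal P$.*
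2. *For $f\in\mathcal S$ with $f\ge2$, we have $\log f\asymp g$ or $\log f\asymp g\log s_i$, for some $g\in\mathcal S$ and some $i$.*
3. *Every nonzero element of $\mathcal M$ has the magnitude of an element of $\mathcal G$.*
4. *The family $\mathcal D$ contains $\langle X\rangle$ for all $X\subseteq\mathcal S$. It is stable under multiplication by elements of $\mathcal P$, by elements of $\mathcal S$, and by $\log f$ for $f\in\mathcal S$, $f\ge2$.*

*Proof:* Parts 1 and 2 follow by induction on expressions, using
$$\log(f+g)\in\max(\log f,\log g)+O(1),\qquad\log f^g=g\log f,\qquad\log f!\sim f\log f.$$
Part 3 follows from Part 2, since a finite sum of positive elements has the magnitude of its largest term. Part 4 follows from Parts 1 and 2, since $\log s_i\in\mathcal P$. $\blacksquare$

## 3. Steps

### 3.1 Chains

**Definition 3.1.1** *(Step)* A *chain* is a weakly increasing sequence $(a_k)_{k\ge0}$ in $\mathbb T$. A convex subgroup $H$ is its *step* if, for some $l$, the differences $a_k-a_l$ with $k\ge l$ lie in $H$ and are cofinal in $H$.

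A chain has at most one step, and it has step $H$ if and only if any given subsequence does. We may therefore pass to subsequences freely. Every sequence in a well-ordered set has a subsequence which is a chain.

An eventually constant chain has step $\{0\}$. The chains $1-2^{-k}$ and $1-x^{-k}$ have no step.

A chain of nonnegative elements is *doubling* if for every $k$ there is an $l$ with $a_l\ge2a_k$. Such a chain has step $\langle a_0,a_1,\dots\rangle$. Any other chain of nonnegative elements is *confined*. After dropping some terms, a confined chain satisfies $0<a_0\le a_k<2a_0$, and we call the magnitude of $a_0$ the magnitude of the chain. A positive chain bounded by a fixed real multiple of one of its terms is confined.

**Proposition 3.1.2** *(Calculus of Steps) Let $(a_k)$ and $(b_k)$ be chains with steps $H$ and $K$.*

1. *$(a_k+b_k)$ has step $H\cup K$.*
2. *If $a_k,b_k>0$, $a_k\asymp a$ and $b_k\asymp b$ for all $k$, then $(a_kb_k)$ has step $bH\cup aK$.*
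3. *If $a_k>0$ and $a_k\asymp a$ for all $k$, then $(\log a_k)$ has step $a^{-1}H$.*
4. *If $H\subseteq o(1)$, then $(e^{a_k})$ has step $e^{a_l}H$ for all large $l$.*
5. *If $a_k,a$ are positive infinite and $a_k\asymp a$ for all $k$, then $(\log a_k!)$ has step $(\log a)H$.*
6. *If $H\supsetneq O(1)$, then every chain $(c_k)$ with $c_k-a_k\in O(1)$ has step $H$.*

Here the union of two convex subgroups is simply the larger one.

*Proof:* Drop terms so that $l=0$ in Definition 3.1.1. Part 1 is clear.

For Part 2, write
$$a_kb_k-a_0b_0=a_k(b_k-b_0)+b_0(a_k-a_0).$$
This lies in $aK\cup bH$, and is at least each of $a_0(b_k-b_0)$ and $b_0(a_k-a_0)$.

In Part 3, either $H=O(a)$ or $H\subseteq o(a)$. In the first case $a_k/a_0$ is cofinal in $O(1)$, and so is its logarithm. In the second case $\log a_k-\log a_0\sim(a_k-a_0)/a_0$ whenever $a_k\ne a_0$.

Parts 4 and 5 follow in the same way from $e^\epsilon-1\sim\epsilon$ for nonzero infinitesimal $\epsilon$, and from (1).

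In Part 6, the differences $c_k-c_0$ lie in $H$. Given $h\in H$, choose a positive infinite $h'\in H$. For large $k$ we have $a_k-a_0\ge h+h'$, and hence $c_k-c_0\ge h$. $\blacksquare$

**Lemma 3.1.3** *(Splitting) Let $A$ be a well-ordered set of positive elements, and let $X$ be the set of its finite sums, including $0$. Every confined chain in $X$ of magnitude $b$ has a subsequence which is the sum of*

- *finitely many confined chains in $A$ of magnitude $b$, and*
- *one chain in $X$ which is doubling, or confined of magnitude less than $b$.*

*Proof:* Write each term as a sum of elements of $A$. There is a least element of $A$ of magnitude $b$, and the chain is bounded by a real multiple of it. So the number of summands of magnitude $b$ is bounded, and we may assume it constant.

The remaining summands add up to some $v_k\in X$ with $v_k\prec b$. Since $A$ and $X$ are well-ordered, we may pass to a subsequence along which $(v_k)$ and each sequence of summands of magnitude $b$ are chains. These chains have the stated properties. $\blacksquare$

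### 3.2 Steps of the Ladder

**Theorem 3.2.1** *(Step Theorem) Every chain in $\mathcal S$ has a step, and this step belongs to $\mathcal D$.*

*Proof:* For doubling chains this is Part 4 of Proposition 2.3.4. For confined chains $(f_k)$ we use induction on the magnitude $b$. By Lemma 3.1.3 and the sum rule, we may assume that the $f_k$ are atoms, all of the same form, and that $f_0\le f_k<2f_0$.

**(Generators)** A chain in $\{1,s_1,\dots,s_r\}$ has step $\{0\}$.

**(Products)** Let $f_k=p_kq_k$, where $(p_k)$ and $(q_k)$ are chains of infinite elements of $\mathcal S$. Then $p_k<2p_0$ and $q_k<2q_0$, so both chains are confined of magnitude less than $b$. By induction they have steps $H,K\in\mathcal D$. Hence $(f_k)$ has step $q_0H\cup p_0K\in\mathcal D$.

**(Powers)** Let $f_k=u_k^{g_k}$, where $(u_k)$ and $(g_k)$ are chains, $u_k\ge2$, and $g_k$ is infinite. We have
$$0\le g_k\log u_k-g_0\log u_0<\log2.\tag{2}$$
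Thus $u_k<2u_0$ and $g_k<g_0+1$. Both chains are confined of magnitude less than $b$, so they have steps $H,K\in\mathcal D$ respectively.

By Parts 2 and 3 of Proposition 3.1.2, the chain $(g_k\log u_k)$ has step $(g_0/u_0)H\cup(\log u_0)K$. By (2), this step lies in $o(1)$. Hence $(f_k)$ has step
$$g_0\,u_0^{\,g_0-1}H\ \cup\ f_0(\log u_0)K.$$
Since $u_0^{\,g_0-1}\in\mathcal P$, this belongs to $\mathcal D$.

**(Factorials)** Let $f_k=u_k!$, where $(u_k)$ is a chain of infinite elements. By (1), $u_k<u_0+1$. By induction $(u_k)$ has a step $H\in\mathcal D$. Then $(\log f_k)$ has step $(\log u_0)H$, which lies in $o(1)$ because $f_k<2f_0$. Hence $(f_k)$ has step $f_0(\log u_0)H\in\mathcal D$. $\blacksquare$

In particular, every chain in $\mathcal H$ has a step in $\mathcal D$.

### 3.3 Logarithmic Steps

To count the members of $\mathcal D$ we must count $\mathcal M$ modulo $O(1)$. So we turn to chains in $\mathcal M$.

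**Lemma 3.3.1** *Every chain in $\mathcal S$ has a subsequence $(f_k)$ of one of the following kinds.*

**(a)** *$f_k\asymp f_0$ for all $k$, and $(\log f_k)$ has a step $f_0^{-1}D\subseteq O(1)$ with $D\in\mathcal D$.*

**(b)** *$\log f_k\in m_k+O(1)$, where $(m_k)$ is a chain in $\mathcal M$ which is strictly increasing modulo $O(1)$. If $(m_k)$ has a step, then $(\log f_k)$ has the same step.*

*Proof:* We may assume that the magnitudes of the $f_k$ are constant or strictly increasing. In the first case apply Theorem 3.2.1 and Part 3 of Proposition 3.1.2. In the second apply Part 1 of Proposition 2.3.4 and Part 6 of Proposition 3.1.2. $\blacksquare$

**Proposition 3.3.2** *Every chain in $\mathcal M$, and every chain in $\log\mathcal S$, has a step.*

*Proof:* By Lemma 3.3.1 it is enough to treat $\mathcal M$. Doubling chains have steps. For confined chains we use induction on the magnitude $b$. By Lemma 3.1.3 we may assume that the chain lies in $\mathcal B$, and we may assume that its terms all have the same form.

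The elements $\log s_i$ and $\log\log s_i$ are finite in number, so they give step $\{0\}$.

If the terms are $\log f_k!$, then $(f_k)$ is confined, since $\log f_k!\sim f_k\log f_k$. Theorem 3.2.1 and Part 5 of Proposition 3.1.2 give a step.

Finally, let the terms be $h_k\log f_k$, where $(h_k)$ and $(f_k)$ are chains. Both $(h_k)$ and $(\log f_k)$ are confined, and the first has a step. So does the second, by Lemma 3.3.1. Indeed, in case (b) we have $m_k\preceq\log f_k\prec b$, so either $(m_k)$ is doubling or the induction hypothesis applies to it. The product rule completes the proof. $\blacksquare$

Unlike those of $\mathcal S$, the steps of $\mathcal M$ need not form a well-ordered family (see §5.1). We shall see that they do so within a coset, provided we ignore the small ones.

For a convex subgroup $U\supseteq O(1)$, put
$$U^\flat=\langle\mathcal G\cap U\rangle.$$
Then $O(1)\subseteq U^\flat\subseteq U$, and $\mathcal M\cap U\subseteq U^\flat$ by Proposition 2.3.4. Since $\mathcal G$ is stable under multiplication by $\mathcal S$,
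$$h\,(h^{-1}U)^\flat\subseteq U^\flat\qquad\text{for }h\in\mathcal H\cap U.\tag{3}$$

**Theorem 3.3.3** *(Finiteness Theorem) Let $a\in\mathcal M$, and let $U\supseteq O(1)$ be a convex subgroup. There is a finite set $R(a,U)$ of positive transseries with the following property. If a chain in $\mathcal M\cap(a+U)$ has step $H\supsetneq U^\flat$, then $H=tD$ for some $t\in R(a,U)$ and $D\in\mathcal D$.*

*Proof:* We use induction on the magnitude of $a$, for all $U$ at once. If $a\in U$, the chain lies in $U^\flat$ and there is nothing to prove. Assume $a\notin U$.

Apply (W2) to the image of $\mathcal B\setminus U$ in $\mathbb T/U$. There are only finitely many ways to write $a+U$ as a sum of cosets $b_1+U,\dots,b_p+U$ with $b_j\in\mathcal B\setminus U$. Fix representatives $b_j$ for each way. Note that $b_j\preceq a$.

A subsequence of the given chain is a sum of chains in the sets $\mathcal B\cap(b_j+U)$ and one chain in $\mathcal M\cap U$. All of these have steps, and $H$ is the largest. The last chain has its step inside $U^\flat$. It therefore suffices to find finitely many multipliers $t$ for the chains in one set
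$$\mathcal B\cap(b+U),\qquad b\in\mathcal B\setminus U,\quad b\preceq a.$$
All terms of such a chain are $\sim b$, and we may assume that they have the same form. The forms $\log s_i$ and $\log\log s_i$ give step $\{0\}$.

**(Factorials)** If the terms are $\log f_k!$, then $f_k\log f_k\sim b$. Hence $\log f_k\sim\log b$ and $f_k\sim b/\log b$. By Theorem 3.2.1 and Proposition 3.1.2, $H=(\log b)D$ with $D\in\mathcal D$.

**(Powers)** Suppose that the terms are $h_k\log f_k$. Since $b\notin U$, the set $Q=1+b^{-1}U$ is a convex subgroup of the *multiplicative* group of positive transseries, and $b+U=bQ$.

Apply (W1) in the quotient by $Q$. There are only finitely many pairs of cosets $hQ$, $(\log f)Q$ whose product is $bQ$, with $h\in\mathcal H$, $f\in\mathcal S$ and $f\ge2$. Fix a representative $(h,f)$ for each pair. After passing to a subsequence, $(h_k)$ and $(f_k)$ are chains, and for one of these representatives
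$$h_k\in hQ,\qquad\log f_k\in(\log f)Q=\log f+h^{-1}U.$$

Let $D\in\mathcal D$ be the step of $(h_k)$, and let $K$ be the step of $(\log f_k)$. Then $H=(\log f)D\cup hK$. If $H=(\log f)D$, the multiplier $\log f$ serves. Suppose instead that $H=hK$. There are two cases.

*When $h\notin U$.* Then $h^{-1}U\subseteq o(1)$, so $f_k\sim f$. By Lemma 3.3.1(a), $fK\in\mathcal D$. The multiplier $h/f$ serves.

*When $h\in U$.* Then $U'=h^{-1}U$ contains $O(1)$. By (3),
$$K\supsetneq(U')^\flat\supseteq O(1).$$
So we are in case (b) of Lemma 3.3.1. Fix $a'\in\mathcal M$ with $\log f\in a'+O(1)$. Then $K$ is the step of a chain in $\mathcal M\cap(a'+U')$. Since $h$ is infinite,
$$a'\preceq\log f\prec h\log f\asymp b\preceq a.$$
The induction hypothesis applies, and the multipliers in $hR(a',U')$ serve.

Only finitely many representatives $b$ and $(h,f)$ occur, and they do not depend on the chain. So finitely many multipliers suffice. $\blacksquare$

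## 4. Order Types

### 4.1 Counting by Steps

**Lemma 4.1.1** *(Counting Lemma) Let $X\subseteq\mathbb T$ be a countable well-ordered set in which every chain has a step, and let $V$ be a convex subgroup. Suppose that the steps of chains in $X$ which properly contain $V$ form a well-ordered family of type $d$. Then*
$$\operatorname{ot}(X/V)<\omega^{d+1}.$$

*Proof:* We use induction on $d$. Suppose the conclusion fails, and let $X'\subseteq X$ be a set of representatives of the first $\omega^{d+1}$ elements of $X/V$. A strictly increasing cofinal sequence in $X'$ has a step $H\supsetneq V$. For $d=0$ this is already a contradiction.

Some final segment of $X'$ lies in one coset of $H$, and it still has type $\omega^{d+1}$. Let $Y$ be the initial part of this segment of type $\omega^d$. Then $Y$ is bounded above within the coset, so every step of a chain in $Y$ is a proper subgroup of $H$.

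Those steps which properly contain $V$ therefore form a family of type $d'<d$. By induction,
$$\omega^d=\operatorname{ot}(Y/V)<\omega^{d'+1}\le\omega^d,$$
a contradiction. $\blacksquare$

### 4.2 Windows

**Definition 4.2.1** *(Window Ordinals)* For positive infinite $w$, put
$$\gamma(w)=\sup_{c>0}\ \operatorname{ot}\{\text{magnitudes of the }p\in\mathcal P\text{ with }c\preceq p\preceq cw\},$$
$$\lambda(w)=\sup_{a\in\mathbb T}\ \operatorname{ot}\big((\mathcal M\cap(a+O(w)))/O(1)\big).$$

The suprema run over all positions of the window. This is needed because we have no control over the multipliers in Theorem 3.3.3.

**Proposition 4.2.2** *Let $w$ be positive infinite.*

1. *$\gamma(e^w)\le\lambda(w)$.*
2. *For $c>0$, the family of $D\in\mathcal D$ with $c\in D\subseteq O(cw)$ is well-ordered of type at most $\gamma(w)+1$.*
3. *$\operatorname{ot}(\mathcal S\cap O(w))<\omega^{\gamma(w)+2}$.*

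*Proof:* **(1)** Take logarithms. Two positive elements have the same magnitude exactly when their logarithms agree modulo $O(1)$.

**(2)** Such a $D$ is generated by the $p\in\mathcal P\cap D$ with $c\preceq p\preceq cw$. So it is determined by an initial segment of the set of magnitudes in Definition 4.2.1.

**(3)** By Theorem 3.2.1, a nonzero step of a chain in $\mathcal S\cap O(w)$ belongs to $\mathcal D$, contains $1$, and lies in $O(w)$. Apply Part 2 with $c=1$, and Lemma 4.1.1 with $V=\{0\}$. $\blacksquare$

We now bound $\lambda$ in terms of $\gamma$ at the same width. Together with Part 1 above, this gives a recursion.

**Theorem 4.2.3** *(Recurrence) Let $w$ be positive infinite, and put $\theta=(\gamma(w)+1)\cdot\omega$. Then*
$$\lambda(w)\le\omega^{\theta\cdot\theta}.$$

*Proof:* We first claim that for every convex subgroup $U$ with $O(1)\subseteq U\subseteq O(w)$, and every $a$,
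$$\operatorname{ot}\big((\mathcal M\cap(a+U))/U^\flat\big)\le\omega^\theta.\tag{4}$$
We may assume $a\in\mathcal M$. By Theorem 3.3.3, a step $H\supsetneq U^\flat$ of a chain in $\mathcal M\cap(a+U)$ has the form $tD$, with $t\in R(a,U)$ and $D\in\mathcal D$. Since $1\in H\subseteq O(w)$, we have $t^{-1}\in D\subseteq O(t^{-1}w)$.

For each $t$, these steps form a well-ordered family of type at most $\gamma(w)+1$. By (W3), all of them together have type less than $\theta$. Lemma 4.1.1 now gives (4).

Next, let $(g_\xi)_{\xi<\delta}$ represent, in increasing order, the infinite magnitudes of elements of $\mathcal G\cap O(w)$. The set $\mathcal G$ is a finite union of sets $t\mathcal S$ with $t\geq1$, and the magnitudes in $\mathcal S\cap O(w)$ have type at most $\gamma(w)$. Hence $\delta<\theta$ by (W3).

For $\xi\le\delta$, let $V_\xi$ be the convex subgroup generated by $1$ and the $g_\eta$ with $\eta<\xi$. Then $V_0=O(1)$ and $V_\delta=O(w)^\flat$, and for $\xi<\delta$,
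$$V_\xi=o(g_\xi)^\flat,\qquad V_{\xi+1}=O(g_\xi).$$
Put
$$\beta_\xi=\sup_a\ \operatorname{ot}\big((\mathcal M\cap(a+V_\xi))/O(1)\big).$$
We show by induction that $\beta_\xi\le\omega^{(\theta+2)\cdot\xi}$. Clearly $\beta_0=1$.

**(Successors)** Within a coset of $O(g_\xi)$, the only possible step properly containing $o(g_\xi)$ is $O(g_\xi)$. By Lemma 4.1.1, the cosets of $o(g_\xi)$ in it which meet $\mathcal M$ have type less than $\omega^2$. Within each of these, the cosets of $V_\xi$ which meet $\mathcal M$ have type at most $\omega^\theta$, by (4). Hence
$$\beta_{\xi+1}\le\beta_\xi\cdot\omega^\theta\cdot\omega^2.$$

**(Limits)** Let $m$ be the least element of a nonempty set $\mathcal M\cap(a+V_\xi)$. This set is the union of its initial segments $\mathcal M\cap(m+V_\eta)$, $\eta<\xi$. Hence $\beta_\xi\le\sup_{\eta<\xi}\beta_\eta$.

Finally, apply (4) with $U=O(w)$:
$$\lambda(w)\le\beta_\delta\cdot\omega^\theta\le\omega^{(\theta+2)(\delta+1)}\le\omega^{(\theta+2)\cdot\theta}=\omega^{\theta\cdot\theta}.$$
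The last equality holds because $\theta$ is a limit ordinal. $\blacksquare$

### 4.3 Skolem's Conjecture

The lower bound is Skolem's construction. Put $F_0=0$. For $0<\alpha<\varepsilon_0$, with Cantor normal form $\alpha=\omega^{\alpha_1}+\dots+\omega^{\alpha_p}$, $\alpha_1\ge\dots\ge\alpha_p$, put
$$F_\alpha=s_1^{F_{\alpha_1}}+\dots+s_1^{F_{\alpha_p}}\in\mathcal S.$$

**Lemma 4.3.1** *If $\alpha<\beta<\varepsilon_0$, then $F_\alpha+1\le F_\beta$.*

*Proof:* Use induction on $\beta$, and cancel the common initial terms of the two normal forms. If no term of $\alpha$ remains, we are done. Otherwise let $\omega^\eta$ be the first remaining term of $\beta$. By induction, each remaining term of $F_\alpha$ is at most $s_1^{F_\eta-1}$. Their sum is thus of smaller magnitude than the infinite element $s_1^{F_\eta}$. $\blacksquare$

**Theorem 4.3.2** *(Length of a Ladder) Every ladder $\mathcal S$, with or without the factorial, has order type $\varepsilon_0$. In particular, $\operatorname{ot}(\mathrm{Sk})=\varepsilon_0$.*

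*Proof:* Choose $d$ so that $\mathbb T_d$ contains all the $s_i$, $\log s_i$ and $\log\log s_i$. Induction on expressions shows that $f$ and $\log f$ lie in $\mathbb T_d$ for every $f\in\mathcal S$. For a sum with $g\le f$, use
$$\log(f+g)=\log f+\log(1+g/f),$$
where $1+g/f$ is a positive real multiple of $1+\epsilon$ for an infinitesimal $\epsilon\in\mathbb T_d$. The other cases are immediate. Hence $\mathcal M\subseteq\mathbb T_d$.

By (T3), $\mathbb T_d\cap O(\ell_{d+1})\subseteq O(1)$. So two elements of $\mathcal M$ which agree modulo $O(\ell_{d+1})$ agree modulo $O(1)$. That is,
$$\lambda(\ell_{d+1})=1.$$

Put $w_0=\ell_{d+1}$ and $w_{j+1}=e^{w_j}$. If $\lambda(w_j)<\varepsilon_0$, then $\gamma(w_{j+1})<\varepsilon_0$ by Proposition 4.2.2, and then $\lambda(w_{j+1})<\varepsilon_0$ by Theorem 4.2.3. Thus $\gamma(w_j)<\varepsilon_0$ for all $j\ge1$.

By Part 3 of Proposition 4.2.2, each initial segment $\mathcal S\cap O(w_j)$ has type less than $\varepsilon_0$. These segments exhaust $\mathcal S$, so $\operatorname{ot}(\mathcal S)\le\varepsilon_0$. Lemma 4.3.1 gives the reverse inequality. $\blacksquare$

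### 4.4D Towers

In this section $\mathcal S=\mathrm{Sk}$. The recursion costs exactly one power of $\omega$ for each exponential. It therefore gives exact values, once we have a sharp estimate for windows of polynomial width.

Define increasing groups of monomials $\mathfrak M_n$, and sets $\mathfrak N_n$, by $\mathfrak M_0=x^{\mathbb Z}$ and
$$\mathfrak N_n=\{\mathfrak m,\ \mathfrak m\ell_1:\ \mathfrak m\in\mathfrak M_n,\ \mathfrak m\succ1\},$$
$$\mathfrak M_{n+1}=\{x^ke^L:\ k\in\mathbb Z,\ L\in\mathbb T,\ \operatorname{supp}L\subseteq\mathfrak N_n\}.$$
Let $\mathfrak M=\bigcup_n\mathfrak M_n$. Then
$$\text{every }\mathfrak m\in\mathfrak M\text{ either lies in }x^{\mathbb Z}\text{ or satisfies }\log\mathfrak m\succeq x.\tag{5}$$
Indeed, if this holds in $\mathfrak M_n$, then every element of $\mathfrak N_n$ is $\succeq x$, and so it holds in $\mathfrak M_{n+1}$.

The next lemma is a variant of the result of [BM] that Skolem functions have no infinitesimal terms.

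**Lemma 4.4.1D** *For every $f\in\mathrm{Sk}$ there is an $n$ such that all monomials of $f$ lie in $\mathfrak M_n$ and are $\succeq1$. The constant term of $f$ is an integer.*

*Proof:* These properties hold for $1$ and $x$, and pass to sums and products. It remains to treat $u^g$, where $u\ge2$, $g$ is infinite, and both $u$ and $g$ satisfy the lemma with the same $n$.

Write $u=c\,\mathfrak m(1+\epsilon)$, where $\mathfrak m$ is the leading monomial of $u$. Then
$$g\log u=g\log\mathfrak m+g\big(\log c+\log(1+\epsilon)\big).$$
Since $g$ has integer constant term and no infinitesimal terms, the first summand is an integer multiple of $\ell_1$ plus a series supported in $\mathfrak N_n$.

The second summand is supported in $\mathfrak M_n$. The monomials of $\epsilon$ are $\succeq\mathfrak m^{-1}$, so each monomial of the second summand is $\succeq\mathfrak m^{-j}$ for some integer $j\geq0$. Let $\eta$ be its infinitesimal part. Then
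$$u^g=c'\,\mathfrak n\,e^\eta,\qquad c'\in\mathbb R^{>0},\quad\mathfrak n\in\mathfrak M_{n+1}.$$
Each monomial of $e^\eta$ lies in $\mathfrak M_n$ and is $\succeq\mathfrak m^{-j}$ for some $j$. Since $\mathfrak n\asymp u^g\succ\mathfrak m^j$ for every $j$, all monomials of $u^g$ are infinite and lie in $\mathfrak M_{n+1}$. $\blacksquare$

**Corollary 4.4.2D** *For every integer $N\geq1$, $\lambda(x^N)\le\omega^{2N+2}$.*

*Proof:* By Lemma 4.4.1D, the elements of $\mathcal M$, and hence their differences, are supported in $\mathfrak M\cup\mathfrak M\ell_1\cup\{\ell_2\}$. By (5), the infinite monomials of this set which are $\preceq x^N$ are
$$\ell_2,\qquad x^k\ell_1\ \ (0\le k<N),\qquad x^k\ \ (1\le k\le N).$$
A step is generated by differences. So every step $H$ of a chain in $\mathcal M$ with $O(1)\subsetneq H\subseteq O(x^N)$ equals $O(\mathfrak n)$ for one of these $2N+1$ monomials $\mathfrak n$. Apply Lemma 4.1.1. $\blacksquare$

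Put $t_{1,N}=x^N$ and $t_{n+1,N}=\exp t_{n,N}$. Let $W_n$ be the set of nonnegative transseries which are at most $t_{n,N}$ for some $N\geq1$.

For $w\ge1$, we have $w\in W_{n+1}$ exactly when $\log w\in W_n$. It follows by induction that $W_n$ is closed under sums and products, and that its elements are less than $e_n$.

**Lemma 4.4.3D** *For $n\ge1$, $\{f\in\mathrm{Sk}:f<e_n\}=\mathrm{Sk}\cap W_n$.*

*Proof:* We show that $f<e_n$ implies $f\in W_n$, by induction on $n$ and then on the expression for $f$. Only the case $f=u^g$, with $u\ge2$ and $g$ infinite, needs attention.

From $2^g\le f<e_n$ we get $g<e_{n-1}$. Every infinite Skolem function is at least $x$, so $n\ge2$, and $g\in W_{n-1}$ by induction. Also $u\in W_n$. Hence $\log f=g\log u\in W_{n-1}$. $\blacksquare$

**Theorem 4.4.4D** *(Tower Theorem) For every $n\ge0$, the Skolem functions less than $e_n$ have order type $\omega_{n+1}$.*

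*Proof:* For $n=0$ these functions are the positive integers. For $n=1$ they are the nonzero polynomials with nonnegative integer coefficients. Both cases are clear, so we are concerned with $n\ge2$.

**(Lower bound)** Induction on $n$ shows that $F_\alpha\in W_n$ whenever $\alpha<\omega_{n+1}$. Apply Lemma 4.3.1.

**(Upper bound)** We claim that
$$\lambda(t_{j,N})<\omega_{j+1}\qquad\text{for all }j,N\ge1.$$
For $j=1$ this is Corollary 4.4.2D. If it holds for $j$, then $\gamma(t_{j+1,N})<\omega_{j+1}$ by Proposition 4.2.2. The ordinals below $\omega_{j+1}$ include $\omega$, and are closed under sums and products. So $\theta\cdot\theta<\omega_{j+1}$ in Theorem 4.2.3, and $\lambda(t_{j+1,N})<\omega_{j+2}$. This proves the claim.

For $n\geq2$ it follows that $\gamma(t_{n,N})<\omega_n$. Hence
$$\operatorname{ot}\big(\mathrm{Sk}\cap O(t_{n,N})\big)<\omega^{\gamma(t_{n,N})+2}<\omega_{n+1}.$$
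By Lemma 4.4.3D, these initial segments exhaust the functions below $e_n$. $\blacksquare$

## 5. Examples

### 5.1 Steps

In Table 1, the index of the chain is $k\ge1$, and $j$ is a fixed positive integer. The steps are computed from Proposition 3.1.2.

**Table 1: Some Chains and Their Steps**

| Chain | Kind | Step |
|---|---|---|
| $x^k$ | doubling | $\langle x,x^2,\dots\rangle$ |
| $(x+k)^x$ | doubling | $O(x^x)$ |
| $(x^2+k)^x$ | confined | $O(x^{2x-1})$ |
| $\log\,(x+k)!$ | confined | $O(\log x)$ |
| $2^x\log(x^j+k)$ | confined | $O(2^x/x^j)$ |

As $j$ increases, the last line gives an infinite decreasing sequence of steps of $\mathcal M$. This is why the Counting Lemma cannot be applied to $\mathcal M$ all at once.

### 5.2 Initial Segments

Table 2 compares our results with the earlier ones.

**Table 2: Order Types of Initial Segments of Sk**

| Functions below | Earlier result | Present result |
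|---|---|---|
| $2^{2^x}$ | $=\omega_3$ [DL] | $=\omega_3$ |
| $2^{x^x}$ | $\le\varepsilon_0$ [BM] | $<\omega_4$ |
| $e_n$, $n\geq3$ | the bound of [Le] | $=\omega_{n+1}$ |
| (all of $\mathrm{Sk}$) | the bound of [Le] | $=\varepsilon_0$ |

**Open Problem 5.2.1D** *What is the exact order type of the Skolem functions below $2^{x^x}$?*

### 5.3 Iterated Logarithms and Factorials

By Theorem 4.3.2, the ladder generated by $x,\log x,\dots,\ell_d$ has length $\varepsilon_0$ for every $d$. The same is true if we add generators such as $x^{\sqrt2}/\log x$, and allow the factorial. The finiteness of the set of generators cannot simply be dropped, since $\ell_0>\ell_1>\ell_2>\cdots$.

In the umbral calculus of [Lo], the powers are only one of many graded sequences of binomial type. This suggests a last question.

**Open Problem 5.3.1** *Does Theorem 4.3.2 remain true when the upper factorial $\Gamma(f+g)/\Gamma(f)$ is admitted as a binary operation?*

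## References

[ADH] M. Aschenbrenner, L. van den Dries and J. van der Hoeven, *Asymptotic Differential Algebra and Model Theory of Transseries*, Ann. of Math. Stud. 195, Princeton University Press, 2017.

[BM] A. Berarducci and M. Mamino, Asymptotic analysis of Skolem's exponential functions, *J. Symbolic Logic* 87 (2022).

[C] P. W. Carruth, Arithmetic of ordinals with applications to the theory of ordered Abelian groups, *Bull. Amer. Math. Soc.* 48 (1942).

[DL] L. van den Dries and H. Levitz, On Skolem's exponential functions below $2^{2^x}$, *Trans. Amer. Math. Soc.* 286 (1984).

[DMM] L. van den Dries, A. Macintyre and D. Marker, Logarithmic-exponential power series, *J. London Math. Soc.* (2) 56 (1997).

[E] A. Ehrenfeucht, Polynomial functions with exponentiation are well ordered, *Algebra Universalis* 3 (1973).

[H] G. H. Hardy, *Orders of Infinity*, Cambridge University Press, 1910.

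[K] J. B. Kruskal, Well-quasi-ordering, the tree theorem, and Vazsonyi's conjecture, *Trans. Amer. Math. Soc.* 95 (1960).

[Le] H. Levitz, An ordinal bound for the set of polynomial functions with exponentiation, *Algebra Universalis* 8 (1978).

[Lo] D. E. Loeb, The iterated logarithmic algebra, *Adv. Math.* 86 (1991).

[N] B. H. Neumann, On ordered division rings, *Trans. Amer. Math. Soc.* 66 (1949).

[S] Th. Skolem, An ordered set of arithmetic functions representing the least $\varepsilon$-number, *Norske Vid. Selsk. Forh.* 29 (1956).
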